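\documentclass[11pt]{article}
\usepackage{amssymb,latexsym,amsmath}

\makeatletter \@addtoreset{equation}{section} \makeatother

\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Definition}[equation]{Definition}
\newenvironment{Proof}{\noindent\emph{Proof\ }}{\hfill$\square$\\}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\res{\arrowvert_}
\newcommand\re{\mathrm{Re}\,}
\newcommand\im{\mathrm{Im}\,}

\title{\textbf{Special Lagrangians, hamiltonian monodromy and the
failure of uniqueness}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract} \noindent
We disprove the uniqueness half of Thomas's conjecture on special
Lagrangians. In every dimension $n\ge3$ we find a compact Calabi-Yau
manifold, with a Ricci-flat metric of holonomy $SU(n)$, in which one
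hamiltonian deformation class contains infinitely many smooth embedded
special Lagrangians. They can be joined through Lagrangians whose phase
is as nearly constant as we like. So the Floer-theoretic hypothesis in
the Thomas-Yau uniqueness theorem cannot be removed, even among almost
calibrated Lagrangians.
\end{abstract}

\section{Introduction}

Let $X$ be a compact Calabi-Yau $n$-fold with Ricci-flat K\"ahler form
$\omega$ and holomorphic volume form $\Omega$. Thomas (\cite{Th}
Conjecture 5.2) proposed that a hamiltonian deformation class of graded
Lagrangians contains a special Lagrangian (SLag) precisely when it is
stable, and that it never contains two. The second assertion is mirror to
the uniqueness of the Hermitian-Yang-Mills connection on a stable bundle.
Thomas and Yau proved it for isotopies generated by a fixed function on
the Lagrangian, and for Lagrangians whose Floer cohomology \cite{FO3} is
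unobstructed (\cite{TY} Lemma 4.2 and Theorem 4.3). The Floer-theoretic
argument has since been generalised and made quantitative \cite{IJO},
\cite{Im}, \cite{Li2}, always for unobstructed Lagrangians. Solomon
\cite{So} showed that SLags are the critical points of a functional which
is convex along geodesics in the space of almost calibrated Lagrangians.
This suggests that uniqueness should hold in that space regardless of
holomorphic discs. As far as we know, the general case has remained open.

Here we show that uniqueness fails in every dimension $n\ge3$ (Theorem
\ref{main}). We construct a simply connected $X$ of holonomy $SU(n)$, and
an open set in its moduli space of embedded SLags, such that \emph{almost
every SLag in this set is hamiltonian isotopic to infinitely many
others}, which converge to it smoothly. The isotopies can be chosen to
keep the phase within any prescribed distance of a constant. Moreover
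these hamiltonian deformation classes are not closed: each has SLags from
other classes in its closure. The bound on $n$ is sharp, since in
dimensions one and two the Floer obstructions vanish and \cite{TY}
applies.

The idea is as follows. If a hamiltonian diffeomorphism preserves a SLag
$L$, then it acts on $H^1(L;\R)$, which parametrises the nearby SLags,
and points in the same orbit are hamiltonian isotopic (Section
\ref{flux}). To get a nontrivial action we take two SLags which almost
meet along a circle, but in fact meet transversally at points near it,
and form their connect sum at these points. Rotating all the necks once
around the circle gives a hamiltonian loop which acts on $H^1$ as a
transvection (Section \ref{sums}). With several circles the orbits need
not be discrete. We write down such a configuration in a flat orbifold
using an elliptic function (Section \ref{eg}), and then resolve the
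orbifold (Section \ref{non}).

The closest precedent is Chekanov's classification \cite{Ch} of product
tori in $\C^n$, $n\ge3$, where hamiltonian isotopic tori also accumulate;
see also Brendel \cite{Br}, who has similar examples with a $T^*S^1$
factor. Those tori have nonzero Maslov class. The method of comparing the
nearby Lagrangians of each flux is Chekanov's. For hamiltonian monodromy
in general see \cite{HLL}, and for closedness of hamiltonian orbits see
Ono \cite{On}, who proved it for unobstructed Lagrangians of Maslov class
zero. The desingularisation of transverse SLags is due to Butscher
\cite{Bu}, Lee \cite{Le} and Joyce \cite{J3}, \cite{J5}, and Lee already
used it to make SLags in flat tori.

All Lagrangians will be smooth, compact, connected and embedded, and
$\approx$ denotes hamiltonian isotopy. The phase $\theta$ of a Lagrangian
$L$ is the argument of $\Omega\res L$; without an orientation it is
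defined modulo $\pi$. Our SLags all have phase zero and are oriented by
$\re\Omega$. For $0<\delta<\pi/2$, a \emph{$\delta$-isotopy} is a
hamiltonian isotopy of Lagrangians along which
\begin{equation} \label{small}
|\theta|<\delta\quad(\mathrm{mod}\ \pi)
\end{equation}
everywhere. Such Lagrangians are graded and almost calibrated.

We stress that the later forms of the conjecture \cite{J}, \cite{Li1},
which concern unobstructed objects of the Fukaya category, are not
contradicted. Our result shows that the restriction made there is
necessary. The proofs use no holomorphic discs and no Floer theory.

\section{Flux and monodromy} \label{flux}

Let $L$ be a SLag, and identify a neighbourhood of it with a
neighbourhood of the zero section in $T^*L$. A Lagrangian $C^1$-close to
$L$ is the graph of a closed one-form, whose class in $H^1(L;\R)$ we call
its \emph{flux}. If two such graphs have the same flux then the line
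segment between the one-forms is a hamiltonian isotopy.

By McLean's theorem \cite{Mc} the SLags near $L$ form a manifold whose
tangent space at $L$ is the space of harmonic one-forms. So the flux is a
coordinate on it, and there is a smooth family of pairwise distinct SLags
$$
L_c,\qquad c\in H^1(L;\R)\ \text{ small},
$$
with $L_0=L$ and $L_c$ of flux $c$.

\begin{Lemma} \label{acts}
Let $\Phi$ be a symplectomorphism with $\Phi(L)=L$, inducing $\Phi_*$ on
$H_1(L;\R)$. For small $c$, the flux of $\Phi(L_c)$ is
$c\circ\Phi_*^{-1}$.
\end{Lemma}

\begin{Proof}
Up to a universal sign, the value of the flux on a loop $\gamma\subset L$
is the symplectic area of a thin cylinder from $\gamma$ to a nearby loop
in $L_c$. Applying $\Phi$ gives a thin cylinder of the same area from
$\Phi(\gamma)$ to a nearby loop in $\Phi(L_c)$.
\end{Proof}

So any hamiltonian $\Phi$ with $\Phi_*\ne\mathrm{id}$ already contradicts
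uniqueness. To get infinitely many SLags in one class we need several
such $\Phi$, suitably related.

\begin{Definition} \label{twistable}
A SLag $L$ is \emph{$\delta$-twistable} if, for some $k\ge2$, there are
classes $e_j\in H_1(L;\R)$ and $\nu_j\in H^1(L;\R)$, and hamiltonian
isotopies $(\Phi_j^s)_{s\in[0,1]}$ starting at the identity, for
$j=1,\ldots,k$, such that
\begin{enumerate}
\item[(a)] $\Phi_j^s(L)$ is a $\delta$-isotopy, $\Phi_j^1(L)=L$, and
$\Phi_j^1$ acts on $H_1(L;\R)$ by $\gamma\mapsto\gamma+\nu_j(\gamma)e_j$;
\item[(b)] $\nu_j(e_l)=0$ for all $j,l$;
\item[(c)] $\nu_1+\ldots+\nu_k=0$, and up to scale this is the only
linear relation among the $\nu_j$;
\item[(d)] every $e_j$ is nonzero, and $e_1,\,e_2$ are linearly
independent.
\end{enumerate}
\end{Definition}

\begin{Lemma} \label{orbit}
Let $L$ be $\delta$-twistable, and fix a norm on $H^1(L;\R)$. For almost
every sufficiently small $c$ there is a non-discrete subgroup
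$\Lambda_c\subset H^1(L;\R)$ such that $L_{c+\lambda}$ is
$\delta$-isotopic to $L_c$ for all $\lambda\in\Lambda_c$ with
$|\lambda|\le|c|$.
\end{Lemma}

\begin{Proof}
As $c\to0$ the Lagrangians $\Phi_j^s(L_c)$ converge smoothly to
$\Phi_j^s(L)$, uniformly in $s$. So for small $c$ they form a
$\delta$-isotopy. By Lemma \ref{acts} and (a), (b), its endpoint has flux
$c-c(e_j)\nu_j$. This endpoint and the SLag of the same flux are graphs
of $C^1$-small one-forms, so the segment between them is also a
$\delta$-isotopy. Thus there is an $R>0$ such that
\begin{equation} \label{step}
L_c\ \text{ is $\delta$-isotopic to }\ L_{c-c(e_j)\nu_j}
\qquad\text{whenever }|c|<R.
\end{equation}

Put $\alpha_j=c(e_j)$. By (d), for almost every $c$ the $\alpha_j$ are
all nonzero and $\alpha_1/\alpha_2\notin\Q$. For such $c$ define
$$
\Lambda_c=\Z\,\alpha_1\nu_1+\ldots+\Z\,\alpha_k\nu_k.
$$
If $\sum n_j\alpha_j\nu_j=0$ with $n_j\in\Z$, then by (c) the numbers
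$n_j\alpha_j$ are all equal. Irrationality forces $n_1=n_2=0$, and then
every $n_j$ vanishes. So $\Lambda_c$ is a free abelian group of rank $k$
inside a vector space of dimension $k-1$, and cannot be discrete.

By (b), every point of $c+\Lambda_c$ takes the value $\alpha_j$ on $e_j$.
Hence (\ref{step}) applies to any two points of $c+\Lambda_c$ which have
norm less than $R$ and differ by $\pm\alpha_j\nu_j$. Given
$\lambda=\sum n_j\alpha_j\nu_j$, let $s$ increase from $0$ to $1$ and
follow the points
$$
c+\sum_j\lfloor sn_j\rfloor\,\alpha_j\nu_j,
$$
changing one coefficient at a time. This gives a chain of such steps from
$c$ to $c+\lambda$, within distance $\sum|\alpha_j||\nu_j|\le C|c|$ of
the straight segment; here $C$ depends only on the $e_j$ and $\nu_j$. If
$|\lambda|\le|c|<R/(C+2)$, the whole chain has norm less than $R$.
\end{Proof}

\section{Connect sums near a circle} \label{sums}

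In this section $X$ has complex dimension three.

\subsection{The connect sum}

Let $L_1,\,L_2$ be SLags meeting transversally. At an intersection point
we can choose unitary coordinates in which their tangent planes are
$\R^3$ and $(e^{i\beta_1},e^{i\beta_2},e^{i\beta_3})\R^3$, with
$\beta_l\in(0,\pi)$. As the phases agree, $\sum\beta_l=m\pi$ with $m=1$
or $2$. Exchanging $L_1$ and $L_2$ replaces $m$ by $3-m$, so in either
case there are Lawlor necks asymptotic to the two planes. The sign of the
intersection is $(-1)^m$, up to a universal sign.

Joyce (\cite{J5} Theorem 9.7) proves the following. Suppose that the
intersection points can be given positive weights so that those with
$m=1$ and those with $m=2$ have the same total weight. Then gluing in
Lawlor necks of the corresponding relative sizes gives a family of
embedded SLags $L^t$, for small $t>0$, which converge to $L_1\cup L_2$ as
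currents when $t\to0$. We need it in this form.

\begin{Theorem}[Joyce] \label{glue}
Suppose that $L_1\cap L_2\ne\emptyset$ and that the intersection number
$L_1.L_2$ is zero. Then there are SLags $L^t$ such that
\begin{enumerate}
\item[(i)] $L^t$ is the connect sum of $L_1$ and $L_2$ at all of their
intersection points, with necks shrinking to these points as $t\to0$;
\item[(ii)] outside any fixed neighbourhood of $L_1\cap L_2$, and for
small $t$, $L^t$ is the graph over $L_1\sqcup L_2$ of an \emph{exact}
one-form, which tends to zero in $C^\infty$.
\end{enumerate}
\end{Theorem}

\begin{Proof}
There are equally many points with $m=1$ and $m=2$, so we may take all
the weights equal. In the construction (\cite{J3} Sections 5--7), $L^t$
is the graph of an exact one-form over an explicit Lagrangian connect
sum, which agrees with $L_1\cup L_2$ outside small balls about the
intersection points. This gives (i) and the exactness in (ii). Since the
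$L^t$ are calibrated they converge as varifolds, with multiplicity one.
By Allard's regularity theorem the convergence is smooth away from
$L_1\cap L_2$.
\end{Proof}

\subsection{The twist}

Fix $r=1/10$ and consider the tube
$$
U=\{(q,p,a,b)\in\R/\Z\times\R\times\R^2\times\R^2\,:\,|p|,\,|a|,\,|b|<r\}.
$$
Write $\zeta=a+ib\in\C^2$, and give $U$ the flat structure
$$
\omega_0=dq\wedge dp+\sum da_l\wedge db_l,\qquad
\Omega_0=d(q+ip)\wedge d\zeta_1\wedge d\zeta_2.
$$
The solid tori $P_1=\{p=0,\,b=0\}$ and $P_2=\{p=0,\,a=0\}$ are special of
phase zero modulo $\pi$, and meet along the $q$-circle.

\begin{Definition} \label{junction}
An \emph{$\epsilon$-junction} of $L_1$ and $L_2$ is a symplectic
embedding $U\subset X$ such that $|\Omega-\Omega_0|<\epsilon$ on $U$, the
set $L_1\cap L_2\cap U$ is nonempty, and
$$
L_1\cap U=\{(p,b)=df_1(q,a)\},\qquad L_2\cap U=\{(p,-a)=df_2(q,b)\}
$$
for single-valued functions $f_i$ on $P_i$ with $\|f_i\|_{C^2}<\epsilon$.
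\end{Definition}

Each junction $U_j$ determines classes $C_j^1\in H_1(L_1;\R)$ and
$C_j^2\in H_1(L_2;\R)$, those of the $q$-circle in the two sheets.

\begin{Theorem} \label{twist}
For each $\delta$ there is an $\epsilon>0$ with the following property.
Let $L_1,\,L_2$ be transverse SLags whose intersection is contained in
$k\ge2$ disjoint $\epsilon$-junctions. Suppose that the vectors
\begin{equation} \label{vectors}
(C_j^1,-C_j^2)\in H_1(L_1;\R)\oplus H_1(L_2;\R),\qquad j=1,\ldots,k,
\end{equation}
are nonzero, and that the first two are linearly independent. Then the
SLag connect sums $L^t$ exist, and are $\delta$-twistable for small $t$.
\end{Theorem}

\begin{Proof}
We write $O(\epsilon)$ for a quantity bounded by an absolute constant
times $\epsilon$. In each junction the signed number of intersection
points is zero: scale the $f_i$ down to zero and then translate $P_1$ by
$r/2$ in the $p$ direction. No intersection point escapes from $U$ in the
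process. So Theorem \ref{glue} applies, and we let $L=L^t$ with $t$
small.

Work in one junction $U=U_j$. The points of $L_1\cap L_2$ in $U$ have
$|p|,|\zeta|=O(\epsilon)$. So $L\cap U$ lies in $\{|p|<r/2\}$, and in the
shell $r/5\le|\zeta|\le4r/5$ it consists of two sheets, which are graphs
of closed one-forms over $P_1$ and $P_2$. By Theorem \ref{glue}(ii), the
periods of $p\,dq+b\cdot da$ on these sheets equal its periods on the
$L_i$, which vanish. Therefore the sheets are the graphs of $df_1'$ and
$df_2'$, for single-valued functions $f_i'$ of $C^2$ norm $O(\epsilon)$.

First we flatten the sheets in the middle of the shell. Fix a smooth
function $\rho$ which is $0$ on $[r/3,2r/3]$ and $1$ outside
$(r/4,3r/4)$, and for $s\in[0,1]$ replace the $f_i'$ by
$$
\big(1-s+s\rho(|a|)\big)f_1',\qquad\big(1-s+s\rho(|b|)\big)f_2'.
$$
These functions still have $C^2$ norm $O(\epsilon)$, so the two sheets
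stay disjoint. We get an exact isotopy of embedded Lagrangians, which is
therefore of the form $K_s(L)$ for a hamiltonian isotopy $K_s$ supported
in $U$. Its endpoint $L'=K_1(L)$ satisfies
\begin{equation} \label{flat}
L'=P_1\cup P_2\quad\text{in the region }\ 2r/5\le|\zeta|\le3r/5.
\end{equation}

Next we rotate the core. Let $\chi$ be a smooth function which is $1$ on
$[0,2r/5]$ and $0$ on $[3r/5,\infty)$. Let $g$ have compact support in
$(-r,r)$, with $g(p)=p$ for $|p|\le r/2$. The hamiltonian
\begin{equation} \label{ham}
H=\chi(|\zeta|)\,g(p)
\end{equation}
has compact support in $U$. Its flow $T_s$ preserves $p$ and $|\zeta|$,
and acts on $L'$ as follows.
\begin{itemize}
\item Where $|\zeta|\le2r/5$ we have $H=p$ near $L'$, so $T_s$ is the
translation $q\mapsto q+s$. In particular $T_1$ is the identity there.
\item In the region (\ref{flat}) we have $p=0$ on $L'$, so $g=0$ and
$g'=1$. Thus $T_s$ is $q\mapsto q+s\chi(|\zeta|)$, which slides each
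$P_i$ along itself.
\item Elsewhere $T_s$ is the identity.
\end{itemize}
Hence $T_1(L')=L'$. Define $\Phi_j^s$ by running $K_s$, then $T_s$, and
then undoing $K_s$. Thus $\Phi_j^1=K_1^{-1}T_1K_1$ preserves $L$.

We check that this gives a $\delta$-isotopy. Since
$|\Omega-\Omega_0|<\epsilon$, the phases of any Lagrangian plane with
respect to $\Omega$ and $\Omega_0$ differ by $O(\epsilon)$. Each tangent
plane of $K_s(L)\cap U$ is tangent either to the SLag $L$ or to a graph
of size $O(\epsilon)$ over some $P_i$. Either way its phase is
$O(\epsilon)$ modulo $\pi$. The same then holds for $T_s(L')$, because
translation in $q$ preserves $\Omega_0$. So (\ref{small}) holds if
$\epsilon$ is small enough.

It remains to compute the action on homology. Let
$S_j^i\subset L$ be the torus where the $i$th sheet meets
$|\zeta|=r/2$ in $U_j$. Cutting $L$ along these $2k$ tori leaves $k+2$
pieces. Two of them, $L_1^\circ$ and $L_2^\circ$, are the complements in
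$L_1$ and $L_2$ of tubes around circles, and so are connected. The other
$k$ are the cores of the junctions. The $j$th core has boundary
$S_j^1\cup S_j^2$, and is connected because it contains a neck.

Let $\nu_j(\gamma)$ be the signed number of times that a loop $\gamma$
enters the $j$th core through $S_j^1$. The signed number of times it
enters through $S_j^2$ is then $-\nu_j(\gamma)$. A path crossing the
region (\ref{flat}) inwards on the $i$th sheet is changed by $T_1$ by
one turn around the $q$-circle of that sheet. So $\Phi_j^1$ acts by
$$
\gamma\ \longmapsto\ \gamma+\nu_j(\gamma)\,e_j,\qquad e_j:=C_j^1-C_j^2.
$$
This proves (a) of Definition \ref{twistable}. The circles $C_l^i$ can be
pushed off all the tori, which gives (b). The tori $S_j^1$ together bound
$L_1^\circ$, so $\sum\nu_j=0$. For $j\ne l$ there is a loop which goes
from $L_1^\circ$ to $L_2^\circ$ through the $j$th core and returns
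through the $l$th. On it $\nu_j=1$, $\nu_l=-1$ and the others vanish, so
there is no further relation, and (c) holds.

Finally, $L$ is obtained from $L_1\sqcup L_2$ by removing 3-balls and
gluing in copies of $S^2\times[0,1]$. By Mayer-Vietoris,
$H_1(L_1;\R)\oplus H_1(L_2;\R)$ injects into $H_1(L;\R)$. The injection
takes the vectors (\ref{vectors}) to the $e_j$, which gives (d).
\end{Proof}

It is essential here that the necks are at isolated points. Had we formed
the family connect sum of \cite{Th} along the whole circle, then $C_j^1$
and $C_j^2$ would have become homologous, and the twist would act
trivially on $H_1$.

\section{An example: SLags in a flat orbifold} \label{eg}

Let $E=\C/(\Z+i\Z)$. Give $E^3$ the coordinates $z_l=x_l+iy_l$, and the
forms $\omega=\sum dx_l\wedge dy_l$ and
$\Omega=dz_1\wedge dz_2\wedge dz_3$. The group $G\cong(\Z/2)^2$ of even
sign changes of the $z_l$ preserves both. We shall find a pair of SLags
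satisfying the hypotheses of Theorem \ref{twist} in the smooth part of
$E^3/G$.

On the first two factors use the hyperk\"ahler rotated coordinates
$$
u=x_1+ix_2,\qquad w=y_2+iy_1,
$$
which again identify $E^2$ with $E\times E$. Since
$$
du\wedge dw=\im(dz_1\wedge dz_2)+i\,(dx_1\wedge dy_1+dx_2\wedge dy_2),
$$
the product of a smooth $(u,w)$-holomorphic curve with a circle
$\{y_3=\mathrm{const}\}$ is a SLag of phase zero.

Our curve is built from the elliptic function
$$
h(u)=\sum_{m\in\Z}\frac1{\cos2\pi(u+im/2)}\,.
$$
It has periods $1$ and $i/2$, and satisfies
\begin{equation} \label{sym}
h(-u)=h(u),\qquad h(u+\tfrac12)=-h(u),\qquad h(\bar u)=\overline{h(u)}.
\end{equation}
On $E$ it has four simple poles, at $\pm\frac14$ and
$\pm\frac14+\frac i2$. By (\ref{sym}) and periodicity it vanishes at the
four points $\pm\frac14\pm\frac i4$, so these are all of its zeros and
they are simple. For the same reasons $h$ is real and finite on the
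circles $\im u=\pm\frac14$. At the 2-torsion points of $E$ it takes the
values $\pm h(0)$, which are real and nonzero.

For small real $\kappa\ne0$ let
$$
\Sigma_\kappa=\{(u,w)\in E\times E\,:\,h(w)=i\kappa\,h(u)\},
$$
with the equality taken in $\mathbb P^1$. The critical values of $h$ lie
in $\C^*$, so for small $\kappa$ they are disjoint from those of
$i\kappa h$, and $\Sigma_\kappa$ is smooth. It is an ample divisor, hence
connected. It is preserved by $(u,w)\mapsto(-u,-w)$, and contains none of
the fixed points, at which $h(w)/h(u)=\pm1$.

The element $(-z_1,-z_2,z_3)$ of $G$ acts on $(u,w)$ as $-1$. The element
$(z_1,-z_2,-z_3)$ acts as $(u,w)\mapsto(\bar u,-\bar w)$, and so
exchanges $\Sigma_\kappa$ with $\Sigma_{-\kappa}$. Therefore $G$ acts
freely on the disjoint union
$$
\widetilde L_1=\big(\Sigma_\kappa\times\{y_3=\tfrac14\}\big)\ \cup\
\big(\Sigma_{-\kappa}\times\{y_3=-\tfrac14\}\big),
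$$
and the quotient
$$
L_1=\widetilde L_1/G\ \cong\ (\Sigma_\kappa/\pm1)\times S^1
$$
is a SLag in the smooth part of $E^3/G$. For the second SLag we take the
flat torus
$$
L_2=\{y_1=x_2=x_3=\tfrac14\}.
$$
Its $G$-translates are pairwise disjoint, so it too embeds in the smooth
part of $E^3/G$.

\begin{Lemma} \label{pair}
Given $\epsilon>0$, for small enough $\kappa>0$ the SLags $L_1$ and $L_2$
meet transversally in eight points. These are contained in four disjoint
$\epsilon$-junctions, for which the vectors (\ref{vectors}) satisfy the
hypothesis of Theorem \ref{twist}.
\end{Lemma}

\begin{Proof}
We work in $E^3$. On $L_2$ we have $\im u=\im w=\frac14$, so $h(u)$ and
$h(w)$ are real and finite. The equation $h(w)=\pm i\kappa h(u)$ then
makes both vanish. So $\widetilde L_1\cap L_2$ consists of the eight
points of $L_2$ with $x_1,y_2,y_3\in\{\pm\frac14\}$.

For $\sigma,\tau\in\{\pm1\}$ define a tube $U_{\sigma\tau}$ by the
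coordinates
$$
q=x_1,\quad p=y_1-\tfrac14,\quad a=(x_2-\tfrac14,\,x_3-\tfrac14),\quad
b=(y_2-\tfrac\sigma4,\,y_3-\tfrac\tau4).
$$
The closures of these four tubes and of all their $G$-translates are
pairwise disjoint, so the tubes embed disjointly in $E^3/G$. Each
contains two of the intersection points. In each, $\omega=\omega_0$ and
$\Omega=\Omega_0$, and the only translate of $L_2$ which appears is
$L_2=P_2$ itself.

In $U_{\sigma\tau}$ the variable $u$ lies in the strip
$|\im u-\frac14|<r$, where $h$ is bounded. The variable $w$ lies in a
square whose closure contains just one zero of $h$, namely
$w_\sigma=\frac\sigma4+\frac i4$. So for small $\kappa$, the part of
$\widetilde L_1$ in the tube is given by $y_3=\tau/4$ and $w=w(u)$, where
$w(u)$ is the unique solution near $w_\sigma$ of
$$
h(w(u))=i\tau\kappa\,h(u).
$$
It is the graph over $P_1$ of a closed one-form whose $C^1$ norm is
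$O(\kappa)$.

To see that this form is exact we compute its period along the circle
$a=0$, that is, $u=q+\frac i4$. Let $w^*=\bar w+\frac i2$ be the
reflection of $w$ in the line $\im w=\frac14$. As $h(u)$ is real on the
circle, (\ref{sym}) gives
$$
h\big(w(u)^*\big)=\overline{h(w(u))}=-i\tau\kappa\,h(u)
=i\tau\kappa\,h(u+\tfrac12).
$$
Thus $w(u+\frac12)=w(u)^*$, so $p=\im w-\frac14$ changes sign under
$q\mapsto q+\frac12$, and $\oint p\,dq=0$. The form is therefore $df_1$
for a single-valued $f_1$ of $C^2$ norm $O(\kappa)$. With $f_2=0$, the
tube is an $\epsilon$-junction for small $\kappa$.

An intersection point is transverse if and only if
$\partial p/\partial q\ne0$ there, the derivative being taken along
$L_1$. At such a point
$$
\frac{\partial p}{\partial q}=\im w'(u)
=\tau\kappa\,\frac{h'(u)}{h'(w_\sigma)}\ne0,
$$
since $h'$ is real and nonzero at the zeros of $h$.

Finally we consider homology. The four classes $C^2_{\sigma\tau}$ are all
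equal to the class of the $x_1$-circle in $L_2$, which is nonzero. So it
is enough to show that $C^1_{++}\ne C^1_{-+}$. These classes are
represented by the loops in $\Sigma_\kappa$ lying over $\im u=\frac14$,
with $w$ near $w_+$ and $w_-$ respectively. There are no poles of $h$ on
the circle $\re u=0$, so for small $\kappa$ it lifts to a loop
$\ell\subset\Sigma_\kappa$ with $w$ near $w_+$. The loop $-\ell$ has $w$
near $-w_+$, which is different from both $w_+$ and $w_-$. Therefore our
first loop meets $\ell\cup(-\ell)$ once, transversally, and the second
misses it. So they have different intersection numbers with the image of
$\ell$ in $\Sigma_\kappa/\pm1$.
\end{Proof}

The same proof applies, without taking the quotient, to the pair
$\Sigma_\kappa\times\{y_3=\frac14\}$ and $L_2$, with the two junctions
$U_{++}$ and $U_{-+}$. So by Theorem \ref{twist} and Lemma \ref{orbit},
uniqueness already fails in the flat torus $E^3$.

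\section{Non-uniqueness} \label{non}

We now pass to manifolds of full holonomy, using the iterated Kummer
construction of \cite{CH}. Let $X_1=E$, with the involution $\iota_1=-1$.
Suppose that $X_n$ has an involution $\iota_n$ which reverses the sign of
$\Omega$ and whose fixed locus is a smooth divisor. Blowing up the fixed
locus of $(\iota_n,-1)$ in $X_n\times E$ and dividing by this involution
gives a smooth projective crepant resolution
\begin{equation} \label{kummer}
X_{n+1}\longrightarrow(X_n\times E)/(\iota_n,-1).
\end{equation}
The map $(\iota_n,1)$ induces an involution $\iota_{n+1}$ on it with the
same properties.

Thus $X_n$ is a crepant resolution of $E^n/G_n$, where $G_n$ is the group
of even sign changes. For $n\ge2$ the group $\Z^{2n}\rtimes G_n$ is
generated by elements with fixed points in $\C^n$. So $E^n/G_n$ is simply
connected, and so is $X_n$, as resolving quotient singularities does not
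change the fundamental group. The holomorphic forms on $X_n$ are the
$G_n$-invariant ones on $E^n$, which occur only in degrees $0$ and $n$.
By the decomposition theorem \cite{Be}, every Ricci-flat K\"ahler metric
on $X_n$ has holonomy $SU(n)$.

\begin{Theorem} \label{main}
Fix $n\ge3$ and $0<\delta<\pi/2$. There are a Ricci-flat K\"ahler metric
on $X_n$ and a SLag $L\subset X_n$, with $b_1(L)>0$, such that the
following hold for almost every $c$ in a neighbourhood of
$0\in H^1(L;\R)$.
\begin{enumerate}
\item[(i)] The hamiltonian deformation class of $L_c$ contains infinitely
many distinct SLags, including a sequence converging to $L_c$ in
$C^\infty$.
\item[(ii)] Each member of this sequence is joined to $L_c$ by a
hamiltonian isotopy along which $|\theta|<\delta$.
\item[(iii)] The class is not closed: there are SLags outside it which
are $C^\infty$ limits of SLags inside it.
\end{enumerate}
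\end{Theorem}

The proof moves our example from the orbifold to $X_3$, applies Theorem
\ref{twist} there, and then raises the dimension one step at a time. The
first and last of these steps use the following lemma.

\begin{Lemma} \label{resolve}
Let $(M,\omega,\Omega)$ be a projective Calabi-Yau manifold with
$[\omega]$ rational, and let $\Gamma$ be a finite group of automorphisms
preserving $\omega$ and $\Omega$. Let $\pi:X\to M/\Gamma$ be a projective
crepant resolution, and $W$ a relatively compact open subset of the
smooth part of $M/\Gamma$. Then for small rational $t>0$ there are
Ricci-flat K\"ahler forms $\omega_t$ on $X$, with rational classes, and
symplectic embeddings
$$
j_t:(W,\omega)\to(X,\omega_t)
$$
which converge to the inclusion in $C^\infty$ as $t\to0$.

Any SLag $N\subset W$ has perturbations $N_t$, the graphs of exact
one-forms tending to zero in $C^\infty$, such that $j_t(N_t)$ is a SLag
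for $(\omega_t,\pi^*\Omega)$.

If $X$ has a holomorphic involution induced by an isometry of $M$, then
$\omega_t$ can be taken to be invariant under it.
\end{Lemma}

\begin{Proof}
Since $M/\Gamma$ is $\Q$-factorial, there is an exceptional divisor $D$
with $-D$ relatively ample (\cite{KM} Lemma 2.62). By averaging we may
take it to be invariant under the involution. The class
$\pi^*[\omega]-t[D]$ is ample for small $t$. Let $\omega_t$ be its
Ricci-flat representative, which is invariant by uniqueness. By Tosatti's
theorem \cite{To} (see also \cite{RZ}), as $t\to0$ the forms $\omega_t$
converge in $C^\infty$, on compact sets away from the exceptional locus,
to the singular Ricci-flat metric in the limiting class. This limit is
the orbifold metric $\omega$.

Away from the exceptional locus, $\omega_t-\omega$ is exact. On a compact
domain with smooth boundary containing $\overline W$ in its interior,
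Hodge theory gives primitives of these forms which tend to zero in
$C^\infty$. Moser's argument then produces $j_t$.

For a small function $f$ on $N$, restrict $\im(j_t^*\pi^*\Omega)$ to the
graph of $df$. This gives a top degree form on $N$, whose integral is
zero because $\Omega$ is closed and $\int_N\im\Omega=0$. At $t=0$ and
$f=0$ the form vanishes, and its derivative in $f$ is a nonzero multiple
of $(\Delta f)\,\mathrm{vol}$. The latter is an isomorphism from
$C^{2,1/2}(N)/\R$ to the $C^{0,1/2}$ forms of integral zero. The implicit
function theorem and elliptic regularity give $N_t$.
\end{Proof}

\subsection*{Proof of Theorem \ref{main}}

We claim that for each $n\ge3$ there is an $\iota_n$-invariant Ricci-flat
K\"ahler form on $X_n$, with rational class, for which $X_n$ contains a
$\delta$-twistable SLag.

For $n=3$, take $\epsilon$ from Theorem \ref{twist}, and let $L_1,\,L_2$
be given by Lemma \ref{pair} with $\epsilon/2$ in place of $\epsilon$.
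Apply Lemma \ref{resolve} to $X_3\to E^3/G$, with $W$ containing both
$L_i$ and the closures of the four tubes. For small $t$ we get two SLags
of phase zero in $X_3$. They still meet transversally, in two points in
each of the tubes $j_t(U_{\sigma\tau})$. The perturbations are
$C^\infty$-small and exact, so in these charts the sheets are still
graphs of single-valued functions, of $C^2$ norm less than $\epsilon$.
Also $j_t^*\pi^*\Omega\to\Omega_0$. So the tubes are $\epsilon$-junctions,
and the vectors (\ref{vectors}) are unchanged. Theorem \ref{twist} now
gives a $\delta$-twistable SLag in $X_3$.

Suppose next that $L\subset X_n$ is $\delta$-twistable. Write $x+iy$ for
the coordinate on $E$, and consider
$$
N=L\times\{y=\tfrac14\}\ \subset\ W=X_n\times\{|y-\tfrac14|<\tfrac15\}.
$$
The closure of $W$ is disjoint from its image under $(\iota_n,-1)$, so it
embeds in the smooth part of the quotient. Multiply the hamiltonians of
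the $\Phi_j^s$ by a function of $y$ which equals $1$ near $\frac14$ and
has compact support in $|y-\frac14|<\frac15$. The resulting isotopies
have compact support in $W$, and equal $\Phi_j^s\times\mathrm{id}$ near
$y=\frac14$. They make $N$ $\delta$-twistable, with the same $e_j$ and
with the pullbacks of the $\nu_j$.

Now apply Lemma \ref{resolve} to (\ref{kummer}). As $N_t$ is a small
exact graph, we can write $N_t=\Psi_t(N)$ for hamiltonian diffeomorphisms
$\Psi_t$ which are supported in $W$ and tend to the identity in
$C^\infty$. Conjugate our isotopies by $j_t\Psi_t$ and extend them by the
identity to $X_{n+1}$. Their time one maps preserve the SLag $j_t(N_t)$,
and act on its homology as before. The strict inequality (\ref{small})
persists for small $t$. So $j_t(N_t)$ is $\delta$-twistable, and the
claim follows by induction.

Parts (i) and (ii) are now given by Lemma \ref{orbit}, on choosing
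distinct elements $\lambda\in\Lambda_c$ tending to zero.

For (iii), the closure of the non-discrete group $\Lambda_c$ contains a
line. So there are uncountably many $c'$ for which $L_{c'}$ is a
$C^\infty$ limit of SLags in the class of $L_c$. We show that only
countably many $L_{c'}$ belong to that class. The group of periods
$$
A=\omega\big(H_2(X_n,L_c;\Z)\big)\subset\R
$$
is countable, and is unchanged by hamiltonian isotopy. Since $X_n$ is
simply connected, every loop $\gamma\subset L$ bounds a disc. Adding thin
cylinders to it gives discs with boundary on $L_c$ and on $L_{c'}$, whose
areas differ by $\pm(c'-c)(\gamma)$. So if $L_{c'}\approx L_c$ then
$c'-c$ maps $H_1(L;\Z)$ into $A$, which leaves only countably many
possibilities for $c'$. This completes the proof. \hfill$\square$ \\

The examples do not depend on the special complex structure of $X_n$.
Under a small deformation of it, with $[\omega]$ fixed, Moser's argument
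identifies the Ricci-flat K\"ahler forms. After rotating $\Omega$, the
implicit function theorem used in Lemma \ref{resolve} gives a nearby SLag
in the same hamiltonian deformation class, and this is again
$\delta$-twistable. Notice also that every SLag is a fixed point of mean
curvature flow. So even when that flow converges, its limit is not
determined by the hamiltonian deformation class of the initial
Lagrangian.

Our SLags are spin, being products of orientable 3-manifolds with tori.
By (\cite{TY} Theorem 4.3), then, the $L_c$ of Theorem \ref{main} must
have obstructed Floer cohomology. One can see where the obstruction ought
to come from, although we neither prove nor use this. The two
intersection points in a junction are joined by two thin strips, one for
each arc of the circle between them. After the connect sum these should
become two holomorphic discs of Maslov index zero, whose boundaries
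differ by $e_j$. Their areas on $L_c$ differ by $c(e_j)$, so their
contributions to the obstruction can cancel only when $c(e_j)=0$. This is
exactly the locus fixed by the $j$th twist.

Finally, the method needs $b_1(L)>0$, since it works by changing the
flux. In dimension three this is unavoidable, as rational homology
spheres are covered by \cite{TY}. In higher dimensions a SLag with
$b_1=0$ but $b_2>0$ may still be obstructed, and we do not know whether
two distinct SLags of this kind can be hamiltonian isotopic.

\begin{thebibliography}{FO3}
\small

\bibitem[Be]{Be} A. Beauville, \emph{Vari\'et\'es k\"ahleriennes dont la
premi\`ere classe de Chern est nulle}, J. Differential Geom. \textbf{18}
(1983), 755--782.

\bibitem[Br]{Br} J. Brendel, \emph{Hamiltonian classification of toric
fibres and symmetric probes}, arXiv:2302.00334.

\bibitem[Bu]{Bu} A. Butscher, \emph{Regularizing a singular special
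Lagrangian variety}, Comm. Anal. Geom. \textbf{12} (2004), 733--791.

\bibitem[Ch]{Ch} Yu. V. Chekanov, \emph{Lagrangian tori in a symplectic
vector space and global symplectomorphisms}, Math. Z. \textbf{223}
(1996), 547--559.

\bibitem[CH]{CH} S. Cynk and K. Hulek, \emph{Higher-dimensional modular
Calabi-Yau manifolds}, Canad. Math. Bull. \textbf{50} (2007), 486--503.

\bibitem[FO3]{FO3} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono,
\emph{Lagrangian intersection Floer theory: anomaly and obstruction},
AMS/IP, 2009.

\bibitem[HLL]{HLL} S. Hu, F. Lalonde and R. Leclercq, \emph{Homological
Lagrangian monodromy}, Geom. Topol. \textbf{15} (2011), 1617--1650.

\bibitem[Im]{Im} Y. Imagi, \emph{Generalized Thomas-Yau uniqueness
theorems}, preprint.

\bibitem[IJO]{IJO} Y. Imagi, D. Joyce and J. Oliveira dos Santos,
\emph{Uniqueness results for special Lagrangians and Lagrangian mean
curvature flow expanders in $\C^m$}, Duke Math. J. \textbf{165} (2016),
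847--933.

\bibitem[J1]{J3} D. Joyce, \emph{Special Lagrangian submanifolds with
isolated conical singularities. III. Desingularization, the unobstructed
case}, Ann. Global Anal. Geom. \textbf{26} (2004), 1--58.

\bibitem[J2]{J5} D. Joyce, \emph{Special Lagrangian submanifolds with
isolated conical singularities. V. Survey and applications},
J. Differential Geom. \textbf{63} (2003), 279--347.

\bibitem[J3]{J} D. Joyce, \emph{Conjectures on Bridgeland stability for
Fukaya categories of Calabi-Yau manifolds, special Lagrangians, and
Lagrangian mean curvature flow}, EMS Surv. Math. Sci. \textbf{2} (2015),
1--62.

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of
algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Le]{Le} Y.-I. Lee, \emph{Embedded special Lagrangian
submanifolds in Calabi-Yau manifolds}, Comm. Anal. Geom. \textbf{11}
(2003), 391--423.

\bibitem[Li1]{Li1} Y. Li, \emph{Thomas-Yau conjecture and holomorphic
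curves}, arXiv:2203.01467.

\bibitem[Li2]{Li2} Y. Li, \emph{Quantitative Thomas-Yau uniqueness},
preprint, 2022.

\bibitem[Mc]{Mc} R. C. McLean, \emph{Deformations of calibrated
submanifolds}, Comm. Anal. Geom. \textbf{6} (1998), 705--747.

\bibitem[On]{On} K. Ono, \emph{A question analogous to the flux
conjecture concerning Lagrangian submanifolds}, Proceedings of the
G\"okova Geometry-Topology Conference 2007, 1--14.

\bibitem[RZ]{RZ} W.-D. Ruan and Y. Zhang, \emph{Convergence of Calabi-Yau
manifolds}, Adv. Math. \textbf{228} (2011), 1543--1589.

\bibitem[So]{So} J. P. Solomon, \emph{The Calabi homomorphism, Lagrangian
paths and special Lagrangians}, Math. Ann. \textbf{357} (2013),
1389--1424.

\bibitem[Th]{Th} R. P. Thomas, \emph{Moment maps, monodromy and mirror
manifolds}, in Symplectic geometry and mirror symmetry (Seoul, 2000),
World Scientific, 2001, 467--498.

\bibitem[TY]{TY} R. P. Thomas and S.-T. Yau, \emph{Special Lagrangians,
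stable bundles and mean curvature flow}, Comm. Anal. Geom. \textbf{10}
(2002), 1075--1113.

\bibitem[To]{To} V. Tosatti, \emph{Limits of Calabi-Yau metrics when the
K\"ahler class degenerates}, J. Eur. Math. Soc. \textbf{11} (2009),
755--776.

\end{thebibliography}

\end{document}
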